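\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dx}{\,{\rm d}\boldsymbol x}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\br}{\bar\rho}
\newcommand{\bp}{\bar p}
\newcommand{\bl}{\bar\lambda}
\newcommand{\bmu}{\bar\mu}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{Step #1.}}
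\newcommand{\case}[2]{\par\smallskip\noindent\textbf{Case #1} (#2)\textbf{.}}

\begin{document}

\title[Nonlinear instability of relativistic stars]{Nonlinear instability of relativistic star solutions of the Einstein--Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Static gaseous solutions of the spherically symmetric Einstein--Euler equations are the basic models of neutron stars. The turning point principle of Zel'dovich and Wheeler predicts which of them are unstable, and it has been proved for the linearised equations. We prove the instability for the nonlinear equations. For analytic pressure laws, every star with a growing mode is the limit, as $t\to-\infty$, of an expanding and of a contracting solution with a physical vacuum boundary. We also treat the marginal regime, in which the star lies at a non-degenerate extremum of the mass and has no growing mode. Such a star is still unstable: a solution leaves it at the rate $|t|^{-2}$, contracting at a maximum and expanding at a minimum. For $C^2$ pressure laws we show, in both regimes, that arbitrarily small perturbations force every admissible weak solution out of a fixed neighbourhood of the star, and we bound the time this takes. The main tool is a virial identity attached to mass-preserving deformations along which the free energy is concave or has an inflection.
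\end{abstract}

\subjclass[2020]{35Q75, 35Q31, 35B35, 35R35, 83C05, 85A15}
\keywords{Einstein--Euler equations; relativistic stars; nonlinear instability; turning point principle; physical vacuum; virial identity.}
\maketitle
\tableofcontents

\section{Introduction}

In units where the speed of light and the gravitational constant equal one, a self-gravitating perfect fluid obeys the Einstein--Euler equations
\begin{equation}\label{EE}
\mathrm{Ric}_{ab}-\tfrac12\,\mathrm{Scal}\,\mathsf g_{ab}=8\pi T_{ab},\qquad
T_{ab}=(\rho+p)\mathsf u_a\mathsf u_b+p\,\mathsf g_{ab}.
\end{equation}
Here $\mathsf g$ is the spacetime metric, $\rho\ge0$ the mass-energy density, $p$ the pressure and $\mathsf u$ the four-velocity. We consider spherically symmetric, asymptotically flat solutions with a barotropic law $p=P(\rho)$, and we always assume:
\begin{enumerate}
\item[(P$_1$)] $P\in C^1([0,\infty))\cap C^2((0,\infty))$, $P(0)=P'(0)=0$, $0<P'\le1$ on $(0,\infty)$, and $\liminf_{\rho\to\infty}P(\rho)/\rho>0$.
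\item[(P$_2$)] For some $\gamma\in(1,2)$, $\rho^{2-\gamma}P''(\rho)$ has a finite positive limit as $\rho\to0$.
\end{enumerate}
To construct regular solutions we also use:
\begin{enumerate}
\item[(P$_3$)] $P$ is real analytic on $(0,\infty)$ and extends holomorphically, with $|P(\rho)|\le C|\rho|^\gamma$, to some sector $\{0<|\rho|<\vartheta,\ |\arg\rho|<\vartheta\}$.
\end{enumerate}
All three conditions hold for the ideal neutron gas of Oppenheimer--Volkoff \cite{OV}, where $\gamma=\frac53$. They also hold for the polytropes $p=Kn^\gamma$, with $n$ the baryon density, and for $P=K\rho^\gamma(1+\rho)^{1-\gamma}$ with $0<K\le1$.

\smallskip

The static solutions form a family parametrised by the central redshift $\kappa$; see Makino \cite{Mak98} and Ramming--Rein \cite{RR}. Chandrasekhar \cite{Chandra} derived the equation of their linear radial pulsations. Zel'dovich and Wheeler proposed that stability is lost or regained only at extrema of the mass $M_\kappa$; see \cite{HTWW}. For the linearised equations this is now a theorem. Had\v zi\'c--Lin--Rein \cite{HLR} found a growing mode for all large $\kappa$, and Had\v zi\'c--Lin \cite{HL} proved the turning point principle. Nonlinear instability is listed as an open question in \cite[\S1.3]{HLR}. Simulations show unstable stars either collapsing or migrating to the stable branch \cite{RRK}.

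\smallskip

One obstacle is the surface of the star, where the sound speed vanishes. Disconzi--Ifrim--Tataru \cite{DIT} developed the local theory of this physical vacuum problem on Minkowski space. Makino \cite{Mak16} constructed solutions of \eqref{EE} near a star on prescribed finite time intervals by the Nash--Moser theorem. For liquid stars, whose density jumps at the surface, Hao--Miao \cite{HM} proved nonlinear instability in the hard phase model at large redshift, and Hao--Xu \cite{HX} proved a linear turning point principle. For Newtonian gaseous stars, Jang \cite{Jang} proved nonlinear instability of polytropes with $\frac65<\gamma<\frac43$. Lin--Wu \cite{LW} recently treated general Newtonian pressure laws away from critical points of the mass, assuming, except for polytropes, that a sufficiently regular solution exists. We know of no earlier nonlinear instability theorem for gaseous solutions of \eqref{EE}.

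\smallskip

We prove that a star is nonlinearly unstable if it has a growing mode or lies at a non-degenerate extremum of the mass. Our starting point is the instability argument of Charles \cite{Charles} for rotating Euler--Riesz stars, which builds on Cheng--Cheng--Lin \cite{CCL} and Carrillo--Charles--Chen--Yuan \cite{CCCY}. In that argument the virial is the derivative of a free energy along mass-preserving dilations. The conservation laws keep the solution below the level of the star, and concavity along the dilations turns this deficit into growth. The inflection point, where two critical dilations merge, needs a separate analysis.

\smallskip

Dilations have no special role for \eqref{EE}. We replace them by deformations of the mass function, a variable in which the total mass is linear, along the pulsation modes. In \S\ref{sec:est} we attach a virial to each mode and compare it with the free energy. In \S\ref{sec:grow} we expel weak solutions from the neighbourhood of a star with a growing mode. In \S\ref{sec:marg} we handle the inflection, which now occurs at an extremum of the mass. In \S\ref{sec:exist} we construct regular solutions that leave the star, so that the instability does not depend on an existence assumption.

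\smallskip

For weak solutions the difficulty is that the mass controls the energy density only in $L^1$, while an arbitrarily small mass near the centre can change the metric by an amount of order one. We use two exact identities, \eqref{Fid} and \eqref{Qid}, in which the change of the metric is always multiplied by another small quantity. This gives quadratic error bounds as long as $2m/r$ stays away from $1$, whatever shocks or concentrations occur. The distance we use is a relative entropy in the sense of Dafermos \cite{Daf}; compare the Newtonian stability theory of Lin--Wang--Zhu \cite{LWZ}. Once the problem is reduced to finitely many modes, we conclude with Chetaev's function \cite{Chet}, as Lin--Wu \cite{LW} do, and with the bootstrap of Guo--Strauss \cite{GS}. In the marginal regime we modulate along the family of stars, as Comech--Pelinovsky \cite{CP} do for standing waves.

\smallskip

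For regular solutions the difficulty is the loss of derivatives in a degenerate quasilinear wave equation. We use the mass as a coordinate, as in \cite{Mak16}, and seek superpositions of real exponentials $e^{kt}$ with $k\ge0$. On these the wave operator acts as an elliptic operator, so that no derivative is lost. Such expansions go back to Lyapunov's first method; see \cite{KF} for exponential and power-like asymptotic solutions of ordinary differential equations, and \cite{Costin} for Laplace convolution norms. In the marginal regime the construction requires a certain quadratic coefficient to be non-zero, and we deduce this from the virial estimate.

\section{Preliminaries and results}

We write the metric as $-e^{2\mu}{\rm d}t^2+e^{2\lambda}{\rm d}r^2+r^2{\rm d}\mathbb S^2$. Radial functions are regarded as functions on $\R^3$, with ${\rm d}\boldsymbol x=4\pi r^2{\rm d}r$. The enthalpy $h$ and the baryon density $n$ are given by
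\[
Q(\rho)=\int_0^\rho\frac{P'(s)}{s+P(s)}\dd s,\qquad h=e^{Q},\qquad n=\frac{\rho+P}{h},
\]
so that $n'(\rho)=1/h$ and ${\rm d}p=n\dd h$. For a radial velocity $v\in(-1,1)$, put $W=(1-v^2)^{-1/2}$ and
\[
E=(\rho+p)W^2-p,\quad J=(\rho+p)W^2v,\quad S=(\rho+p)W^2v^2+p,\quad D=nW .
\]
With $\cK:=E-\rho\ge0$ we have
\begin{equation}\label{alg}
S=p+\cK,\qquad J^2=\cK(E+p)=ES-\rho p,\qquad 0\le p\le S\le E,\qquad |J|\le E .
\end{equation}
The $tt$ and $rr$ components of \eqref{EE} determine the metric:
\begin{equation}\label{metric}
\begin{gathered}
m(r)=4\pi\int_0^rEs^2\dd s,\qquad e^{-2\lambda}=1-\frac{2m}r,\\
A:=e^{\mu+\lambda}=\exp\Big(-4\pi\int_r^\infty e^{2\lambda}(E+S)s\dd s\Big).
\end{gathered}
\end{equation}
In particular $\mu'=e^{2\lambda}(m/r^2+4\pi rS)$. The $tr$ component and the law $\nabla_aT^a{}_r=0$ read
\begin{equation}\label{evol}
\begin{cases}
\partial_tm=-4\pi r^2e^{\mu-\lambda}J,\\[1mm]
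\partial_t(r^2e^{2\lambda}J)+\partial_r(r^2AS)=A\big(2rp-e^{2\lambda}m(E+S)\big).
\end{cases}
\end{equation}
The angular components follow from the Bianchi identity. The total mass and the baryon number are
\[
M=\int E\dx,\qquad N=\int e^\lambda D\dx .
\]
For $C^1$ solutions one has $\partial_t(r^2e^\lambda D)+\partial_r(r^2e^\mu Dv)=0$. For a barotropic fluid this is the entropy balance, with entropy $-D$, so admissible shocks can only increase $N$.

\begin{definition}\label{def:weak}
A \emph{state} is a measurable pair $U=(\rho,v)$ with $M<\infty$ and $\sup_r2m/r<1$. An \emph{admissible weak solution} on $[0,T)$ with initial state $U_0$ is a measurable family of states $U(t)$ such that:
\begin{enumerate}
\item[(a)] $2m/r$ is bounded away from $1$, locally uniformly in time;
\item[(b)] \eqref{evol} holds with data $U_0$ in the sense of distributions on $[0,T)\times(0,\infty)$;
\item[(c)] $M(U(t))=M(U_0)$ and $N(U(t))\ge N(U_0)$ for a.e.\ $t$.
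\end{enumerate}
A solution is \emph{regular} if $\rho$ is continuous and positive exactly on a set $\{0\le r<R(t)\}$, the pair $(\rho,v)$ is locally Lipschitz on this set and $C^1$ where $r>0$, and the physical vacuum condition $P'(\rho)\asymp R(t)-r$ holds.
\end{definition}

Let $\xi$ be Lipschitz on $[0,\infty)$, with bounded support and $\xi(0)=0$. By \eqref{alg} and dominated convergence, $\xi$ may be used as a test function in (b). Thus
\begin{equation}\label{weak}
\frac{\rm d}{{\rm d}t}\int_0^\infty m\xi\dd r=-\int e^{\mu-\lambda}J\xi\dx,\qquad
\frac{\rm d}{{\rm d}t}\int e^{2\lambda}J\xi\dx=\cQ_\xi(U(t)),
\end{equation}
where the \emph{virial} is
\begin{equation}\label{virial}
\cQ_\xi(U)=\int A\Big(S\xi'+\frac{2p\xi}r-e^{2\lambda}\frac m{r^2}(E+S)\xi\Big)\dx .
\end{equation}
We identify the two integrals differentiated in \eqref{weak} with their locally Lipschitz representatives.

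\smallskip

The star with central redshift $\kappa>0$ is the state with $v=0$ and $\rho_\kappa=Q^{-1}((z_\kappa)_+)$, where
\begin{equation}\label{TOV}
z_\kappa'=-e^{2\lambda_\kappa}\Big(\frac{m_\kappa}{r^2}+4\pi rp_\kappa\Big),\qquad z_\kappa(0)=\kappa .
\end{equation}
We consider only stars for which $z_\kappa$ has a zero $R_\kappa$. If $\gamma>\frac43$, this holds for every $\kappa$ \cite{Mak98,RR}. Then $z_\kappa=\log c_\kappa-\mu_\kappa$, where $c_\kappa=(1-2M_\kappa/R_\kappa)^{1/2}$. Since $\gamma<2$, the map $z\mapsto Q^{-1}(z_+)$ is $C^1$ on $\R$. The implicit function theorem, applied to \eqref{TOV} as a Volterra equation, shows that $z_\kappa$, $\rho_\kappa$ and $m_\kappa/r^3$ are $C^1$ in $\kappa$, uniformly for bounded $r$. Hence $M_\kappa$ and $c_\kappa$ are $C^1$ as well. The \emph{free energy} relative to the star is
\[
\cF_\kappa(U)=M(U)-M_\kappa-c_\kappa\big(N(U)-N_\kappa\big).
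\]

From now on we fix a star $\kappa_0$ and put $R=R_{\kappa_0}$. Bars denote its quantities, and $\cF=\cF_{\kappa_0}$. With $\alpha=\frac1{\gamma-1}>1$, we have on $(0,R)$
\begin{equation}\label{asym}
\br\asymp(R-r)^\alpha,\qquad Q'(\br)\asymp(R-r)^{1-\alpha},\qquad Q'(\br)\br'=-\bmu'\asymp-r .
\end{equation}
Set
\[
a=\frac{\bar AQ'(\br)}{4\pi r^2},\quad b=\frac{e^{\bmu+3\bl}(2r\bmu'+1)}{r^2},\quad Z=e^{3\bl-\bmu},\quad w=\frac{Z}{4\pi r^2(\br+\bp)} .
\]
Among states at rest, a variation $g$ of $m$ changes $\rho$ by $u=g'/(4\pi r^2)$. To first order it changes $\mu'$ by $(bg+\bar A'Q'(\br)u)/\bar A$. Therefore
\begin{equation}\label{lin}
\text{the linearisation of }\ (Q(\rho)+\mu)'\ \text{ is }\ \bar A^{-1}\big((ag')'+bg\big).
\end{equation}
Chandrasekhar's pulsation equation is $w\,\partial_t^2g=(ag')'+bg$. Its quadratic form is
\[
H(g)=\int_0^R(ag'^2-bg^2)\dd r\quad\text{on}\quad
\cH=\Big\{g\ \Big|\ \int_0^Rag'^2\dd r<\infty,\ g(0)=g(R)=0\Big\}.
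\]
After an integration by parts, $H$ is the form $\langle L_\kappa u,u\rangle$ of \cite{HL} restricted to perturbations $u$ of mean zero. By Lemma \ref{lem:spec}, it has simple eigenvalues $\nu_1<\nu_2<\cdots\to\infty$, with eigenfunctions $\phi_i=r^3\br\,\eta_i$ that are orthonormal in $L^2(w\dd r)$. The $\eta_i$ are Lipschitz, and we choose their signs so that $\eta_i(R)>0$. Zero is an eigenvalue if and only if $\partial_\kappa M_\kappa=0$ at $\kappa_0$.

\begin{definition}
The star has a \emph{growing mode} if $\nu_1<0$, and we then put $\sigma=\sqrt{-\nu_1}$. It lies at a \emph{non-degenerate extremum} of the mass if, for $\kappa$ near $\kappa_0$,
\begin{equation}\label{nondeg}
\iota\,(\bar M-M_\kappa)\asymp(\kappa-\kappa_0)^2,
\end{equation}
where $\iota=1$ at a maximum and $\iota=-1$ at a minimum. It is \emph{marginal} if \eqref{nondeg} holds and $\nu_1=0$.
\end{definition}

A star at a non-degenerate extremum either is marginal or has a growing mode. For a regular solution of mass $\bar M$, we define the displacement $\eta$ by
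\begin{equation}\label{label}
m(t,X(t,s))=\bar m(s),\qquad X(t,s)=s(1+\eta(t,s)),\qquad 0<s<R,
\end{equation}
so that $R(t)=R(1+\eta(t,R))$.

\begin{theorem}[Nonlinear Instability of Relativistic Stars]\label{thm:main}
Suppose {\rm(P$_1$)--(P$_3$)} hold. In each case below there is a regular solution on an interval $(-\infty,-T_0]$, with mass $\bar M$ and baryon number $\bar N$, that has the stated expansion in $C^1([0,R])$ as $t\to-\infty$.
\begin{enumerate}
\item[(a)] If the star has a growing mode, then for either choice of sign
\[
\eta(t)=\pm e^{\sigma t}\eta_1+O(e^{2\sigma t}).
\]
\item[(b)] If the star is marginal, then for some constant $C_0>0$
\[
\eta(t)=-\iota\,C_0\,t^{-2}\eta_1+O(t^{-4}).
\]
\end{enumerate}
In both cases $\rho(t,X(t,s))/\br(s)\to1$ and $v(t,X(t,s))\to0$ uniformly in $s$. In particular, there is $\eps_*>0$ such that regular solutions starting arbitrarily close to the star in these norms later satisfy $|R(t)-R|\ge\eps_*$ and $\|E(t)-\br\|_{L^1(\R^3)}\ge\eps_*$.
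\end{theorem}

Had\v zi\'c--Lin \cite{HL} assume, in addition to $0<P'\le1$, that $\frac43<\gamma<2$, that $P/\rho^\gamma$ is $C^1$ and positive near $\rho=0$, and that $|P-c_s^2\rho|\le CP^{1/2}$ for some $c_s\in(0,1]$. They prove that the number of growing modes increases by one at each extremum of the mass where the mass--radius curve bends counter-clockwise, and that it tends to infinity as $\kappa\to\infty$. Combining this with Theorem \ref{thm:main} answers the question of \cite{HLR} for stars with analytic pressure laws.

\begin{corollary}
Under these assumptions and {\rm(P$_1$)--(P$_3$)}, every star of sufficiently large central redshift is nonlinearly unstable. So are the stars immediately beyond a counter-clockwise turning point, and the stars at non-degenerate extrema of the mass.
\end{corollary}

The next two theorems need neither (P$_3$) nor any regularity or uniqueness of solutions. Fix $\Lambda$ with $\sup_r2\bar m/r<\Lambda<1$, and define
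\[
\cU_\eps=\Big\{U\ \Big|\ \sup_r|m-\bar m|\le\eps,\ \ \sup_r\frac{2m}r\le\Lambda\Big\}.
\]
Here $\Lambda$ may be arbitrarily close to $1$. To leave $\cU_\eps$, a solution must move a definite amount of mass across some sphere or form an almost trapped sphere. We say that a solution on $[0,T)$ \emph{stays in} $\cU_\eps$ if $U(t)\in\cU_\eps$ for a.e.\ $t$. The states that are more tightly bound than the star form the set
\[
\cI=\{U\mid M(U)\le\bar M,\ N(U)\ge\bar N,\ \cF(U)<0\}.
\]

\begin{theorem}\label{thm:grow}
Suppose {\rm(P$_1$)--(P$_2$)} hold and the star has a growing mode.
\begin{enumerate}
\item[(a)] If $\partial_\kappa M_\kappa\ne0$ at $\kappa_0$, there are $\eps,C>0$ with the following property. Every admissible weak solution on $[0,T)$ that starts from some $U_0\in\cI$ and stays in $\cU_\eps$ satisfies
\[
T\le C\log\big(1+|\cF(U_0)|^{-1}\big).
\]
\item[(b)] In all cases there are $\psi\in C_c^\infty((0,R))$ and $\eps,\delta_0>0$ with the following property. For $0<|\delta|<\delta_0$, the state $U_0=(\br+\delta\psi'/(4\pi r^2),0)$ lies in $\cI$, and every admissible weak solution on $[0,T)$ that starts from $U_0$ and stays in $\cU_\eps$ satisfies
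\[
T\le\sigma^{-1}\log(1/|\delta|).
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:marg}
Suppose {\rm(P$_1$)--(P$_2$)} hold and the star is marginal. There are $\eps,C>0$ with the following property. If $\delta:=\iota(M(U_0)-\bar M)>0$ and $\cF(U_0)\le\delta^{3/2}$, then every admissible weak solution on $[0,T)$ that starts from $U_0$ and stays in $\cU_\eps$ satisfies
\[
T\le C\delta^{-1/4}.
\]
\end{theorem}

For small $\delta$, Theorem \ref{thm:marg} applies to $U_0=(\br+\iota\delta u_0,0)$ whenever $u_0\in C_c^\infty((0,R))$ and $\int u_0\dx=1$. Indeed, $\cF(U_0)=O(\delta^2)$ by \eqref{Fid} below.

\begin{remark}
Theorems \ref{thm:grow} and \ref{thm:marg} do not assert that weak solutions exist; they exclude any that remain close to the star. Theorem \ref{thm:main} is unconditional. We do not determine the final state of the solutions, and we do not treat degenerate critical points of the mass at which $\nu_1=0$.
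\end{remark}

\section{The free energy and the virial near a star}\label{sec:est}

Let $i_0$ be the number of eigenvalues $\nu_i\le0$. For $i\le i_0$, the function
\[
\xi_i=\frac{\phi_i}{4\pi r^2(\br+\bp)}=\frac{r\eta_i}{4\pi(1+\bp/\br)}
\]
is Lipschitz on $[0,R]$ by (P$_2$) and \eqref{asym}. We extend it to a Lipschitz function that vanishes for $r\ge R+1$. Put $\chi_i=Z\xi_i$, so that $\chi_i=w\phi_i$ on $(0,R)$, and define
\begin{equation}\label{xy}
x_i(U)=\int_0^\infty(m-m_{\kappa_0})\chi_i\dd r,\qquad y_i(U)=-\int e^{2\lambda}J\xi_i\dx .
\end{equation}

In \S\ref{sec:marg} we shall expand around neighbouring stars. For this reason, \emph{in the rest of this section bars refer to a star $\kappa$ close to $\kappa_0$}, while $R$, $H$, $\phi_i$, $\xi_i$ and $\chi_i$ still belong to $\kappa_0$. All states satisfy $2m/r\le\Lambda$, and constants depend only on $P$, $\kappa_0$ and $\Lambda$. We put $u=E-\br$, $f=m-\bar m$, and
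\[
\cE=E+\bp-\bar hD,\qquad \Psi(E)=E+\bp-\bar hn(E),\qquad V=(1-e^{z_\kappa})_+ .
\]
The weight $V$ vanishes inside the star, and $V\asymp\min\{r-R_\kappa,1\}$ outside it. The distance $d\ge0$ from $U$ to the star $\kappa$ is defined by
\[
d^2=\int(\cE+VE)\dx .
\]

\begin{lemma}\label{lem:point}
We have $\cE\ge\frac12\cK$ and $\cE\ge\Psi(E)\ge C^{-1}\min\{u^2,|u|\}$. Moreover,
\begin{equation}\label{relp}
|S-\bp-P'(\br)u|+|p-\bp-P'(\br)u|\le C\cE .
\end{equation}
\end{lemma}

\begin{proof}
Since $P'\le1$, the ratio $n/h$ is non-decreasing in $\rho$. Integrating ${\rm d}p=(n/h)\,h\dd h$ gives $\bp-p\ge\frac n{2h}(\bar h^2-h^2)$. Hence
\[
\cE=nhW^2-\bar hnW+\bp-p\ge\frac n{2h}\big((hW-\bar h)^2+h^2(W^2-1)\big)\ge\tfrac12\cK .
\]
For $\rho>0$, the bound $P'\le1$ also gives
\[
\log\frac{n(E)}{n(\rho)}=\int_\rho^E\frac{{\rm d}s}{s+P(s)}\ge\int_0^{\cK}\frac{{\rm d}s}{\rho+p+2s}=\tfrac12\log(2W^2-1)\ge\log W .
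\]
Thus $D\le n(E)$, that is, $\cE\ge\Psi(E)$.

Next, $\Psi(\br)=\Psi'(\br)=0$ and $\Psi''=\bar hQ'/h>0$. By (P$_2$), $1+|P''|\le C\Psi''$ on bounded intervals. With the convexity of $\Psi$ and $0\le P'\le1$, this yields both the lower bound for $\Psi$ and $|P(E)-\bp-P'(\br)u|\le C\Psi(E)$. Finally $p\le P(E)\le S=p+\cK$, which gives \eqref{relp}.
\end{proof}

Let $B$ be the ball of radius $R+1$. By (P$_1$), $n(\rho)=o(\rho)$ as $\rho\to\infty$. We may therefore fix $E_*\ge2\max\br$ so large that
\begin{equation}\label{Estar}
(1-\Lambda)^{-1/2}\,\bar h\,n(E)\le\tfrac14E\qquad\text{for }E>E_* .
\end{equation}
Let $G=B\cap\{E\le E_*\}$. On $G^c$ we have $\frac12E\le u\le E$, and $V\ge C^{-1}$ outside $B$. Lemma \ref{lem:point} gives
\begin{equation}\label{split}
\int_Gu^2\dx+\int_{G^c}E\dx+\int\cK\dx\le Cd^2 .
\end{equation}

\begin{lemma}\label{lem:prod}
Suppose $d\le1$, and put $\Omega=\min\{1,d/r\}$. Then $\|u\|_{L^1}\le Cd$,
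\[
\frac{|f|}r+|\lambda-\bl|+|A-\bar A|\le C\Omega,
\]
and
\[
\int_B|J|\dx\le Cd,\qquad \int_B\Omega\,\big(|u|+\cK+|J|+\Omega\big)\dx\le Cd^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{split}, $|f|\le\|u\|_{L^1}\le Cd$. Also $|f|\le r$ and $|\lambda-\bl|\le C|f|/r$. It follows that $e^{2\lambda}(E+S)-e^{2\bl}(\br+\bp)$ has $L^1$ norm at most $Cd$. By \eqref{metric}, $|\log A-\log\bar A|\le Cd/r$. Since $A,\bar A\le1$, the pointwise bounds follow.

By \eqref{alg}, $|J|\le C\cK^{1/2}$ on $G$ and $|J|\le E$ on $G^c$. So $|u|+\cK+|J|$ is the sum of a function of norm $O(d)$ in $L^2(B)$ and a function of norm $O(d^2)$ in $L^1(B)$. It remains to note that $\Omega\le1$ and $\|\Omega\|_{L^2(B)}\le Cd$.
\end{proof}

The next lemma says that the free energy can fail to be coercive only along the modes $\phi_1,\dots,\phi_{i_0}$ or through a change of the total mass.

\begin{lemma}\label{lem:coer}
There are $\eps_0,C>0$ such that, if $|\kappa-\kappa_0|$, $\|f\|_\infty$ and $\cF_\kappa(U)$ are at most $\eps_0$, then $d\le1$ and
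\begin{gather}
C^{-1}d^2\le\cF_\kappa(U)+C\|f\|_\infty^2,\qquad |\cF_\kappa(U)|\le Cd^2,\label{rough}\\
C^{-1}d^2\le\cF_\kappa(U)+C|M-M_\kappa|^2+C\sum_{i\le i_0}\Big(\int_0^\infty f\chi_i\dd r\Big)^2 .\label{coer}
\end{gather}
\end{lemma}

\begin{proof}
\step1 We first derive an identity for $\cF_\kappa$. Put $\beta=c_\kappa/\bar h$, which equals $e^{\bmu}$ inside the star. Then $\bar A-\beta e^{\bl}=V$ and $\bar A'=4\pi r\,c_\kappa\bar ne^{3\bl}$. Since $\bar A=1$ outside the star, an integration by parts gives
\[
\int u(1-\beta e^{\bl})\dx=\int VE\dx+\int_0^\infty f'(1-\bar A)\dd r=\int\Big(VE+c_\kappa\bar ne^{3\bl}\frac fr\Big)\dx .
\]
Inserting $D=\bar n+(u-\cE)/\bar h$ into the definition of $\cF_\kappa$, we obtain
\begin{equation}\label{Fid}
\cF_\kappa(U)=\int\Big(\beta e^\lambda\cE+VE-\beta u(e^\lambda-e^{\bl})-c_\kappa\bar n\Big(e^\lambda-e^{\bl}-e^{3\bl}\frac fr\Big)\Big)\dx .
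\end{equation}
The last bracket is $O(f^2/r^2)$. When $d\le1$, Lemma \ref{lem:prod} gives $|\cF_\kappa|\le Cd^2$.

\step2 On $B\setminus G$ we use $D\le n(E)$, \eqref{Estar} and $\cE\le2E$ to find
\[
e^\lambda\cE-u(e^\lambda-e^{\bl})=e^{\bl}u-e^\lambda\bar h(D-\bar n)\ge\tfrac14E\ge\tfrac18\cE .
\]
Outside $B$ we have $\beta|u||e^\lambda-e^{\bl}|\le C\eps_0E\le\frac12VE$. Hence $\cF_\kappa\ge I_+-I_-$, where
\begin{align*}
I_+&=\int_G\beta e^\lambda\cE\dx+\frac18\int_{G^c}\beta\cE\dx+\frac12\int VE\dx\ \ge\ C^{-1}d^2,\\
I_-&=\int_G\beta u(e^\lambda-e^{\bl})\dx+\int c_\kappa\bar n\Big(e^\lambda-e^{\bl}-e^{3\bl}\frac fr\Big)\dx .
\end{align*}
As $1/r\in L^2(B)$, \eqref{split} gives $|I_-|\le C\|f\|_\infty(d+\|f\|_\infty)$. This proves the first bound in \eqref{rough}, and so $d\le1$ for small $\eps_0$.

\step3 Suppose that \eqref{coer} fails with $\eps_0=1/j$ and $C=j$, for a state $U_j$ and a star $\kappa_j$. By \eqref{rough} we have $0<d_j\to0$ and
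\begin{equation}\label{contra}
\limsup_{j\to\infty}\frac{\cF_{\kappa_j}(U_j)}{d_j^2}\le0,\qquad
\frac{M(U_j)-M_{\kappa_j}}{d_j}\to0,\qquad \frac1{d_j}\int_0^\infty f_j\chi_i\dd r\to0 .
\end{equation}
By \eqref{split}, a subsequence of $u_j\mathbf 1_{G_j}/d_j$ converges weakly in $L^2(B)$ to some $u_\infty$, while $u_j\mathbf 1_{G_j^c}/d_j\to0$ in $L^1$. Thus $f_j/d_j$ converges pointwise and boundedly to $g(r)=\int_{|\boldsymbol x|<r}u_\infty\dx$. The bound $\int V_jE_j\dx\le d_j^2$ forces $u_\infty=0$ for $r>R$. By \eqref{contra}, $g=0$ for $r\ge R$ and $\int_0^Rwg\phi_i\dd r=0$ for $i\le i_0$. In the limits below, bars refer to $\kappa_0$.

Let $\Sigma$ be a compact shell in $\{0<r<R\}$, and let $\Sigma_j=\Sigma\cap\{|u_j|\le d_j^{1/2}\}$. By Lemma \ref{lem:point}, $|\Sigma\setminus\Sigma_j|\le Cd_j$, so $u_j\mathbf 1_{\Sigma_j}/d_j\rightharpoonup u_\infty$ in $L^2(\Sigma)$. On $\Sigma_j$, Taylor's formula for $\Psi$ gives
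\[
\beta_je^{\lambda_j}\cE_j\ge\tfrac12\big(\bar AQ'(\br)-o(1)\big)u_j^2
\]
uniformly. Using weak lower semicontinuity and then enlarging $\Sigma$, we get
\[
\liminf_{j\to\infty}\frac{I_{+,j}}{d_j^2}\ge\frac12\int_0^Rag'^2\dd r .
\]
Since $I_{+,j}\le Cd_j^2$, we see that $g\in\cH$.

By dominated convergence, $(e^{\lambda_j}-e^{\lambda_{\kappa_j}})/d_j\to e^{3\bl}g/r$ in $L^2(B)$. The second integrand of $I_{-,j}/d_j^2$ is bounded by $Cr^{-2}\mathbf 1_B$ and tends to $\frac32c_{\kappa_0}\bar ne^{5\bl}g^2/r^2$. Using the formula for $\bar A'$ and integrating by parts, we find
\begin{equation}\label{Ilim}
\frac{I_{-,j}}{d_j^2}\longrightarrow\int_0^R\frac{e^{\bmu+3\bl}}r\Big(gg'+\frac32(\bl'+\bmu')g^2\Big)\dd r=\frac12\int_0^Rbg^2\dd r .
\end{equation}
There is no boundary term, because $g(R)=0$ and $|g|\le Cr^{3/2}$.

Now \eqref{contra} gives $H(g)\le0$. Since $g$ is orthogonal to every $\phi_i$ with $\nu_i\le0$, it follows that $g=0$. Then $I_{-,j}=o(d_j^2)$, whereas $I_{+,j}\ge C^{-1}d_j^2$. This contradicts \eqref{contra}.
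\end{proof}

\begin{lemma}\label{lem:vir}
Let $\xi=\xi_i$ with $i\le i_0$, and define
\begin{align*}
\omega_\kappa(r)&=\bar A\Big(P'(\br)\Big(\xi'+\frac{2\xi}r\Big)-(1+P'(\br))\bmu'\xi\Big)\\
&\qquad-4\pi\int_r^\infty e^{\bmu+3\bl}(2s\bmu'+1)(\br+\bp)\xi\dd s .
\end{align*}
\begin{enumerate}
\item[(a)] If $d\le1$, then $\cQ_\xi(U)=\int\omega_\kappa u\dx+O(d^2)$.
\item[(b)] $\|\omega_\kappa-\omega_{\kappa_0}\|_\infty\le C|\kappa-\kappa_0|$.
\item[(c)] For $\kappa=\kappa_0$ we have $|\omega_{\kappa_0}-\tilde\omega|\le CV$, where
\[
\tilde\omega(r)=-\bmu'(R)\xi_i(R)-\nu_i\int_R^r\chi_i\dd s .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We subtract $0=4\pi\int_0^\infty(Ar^2\bp\,\xi)'\dd r$ from \eqref{virial}. We use $\bp'=-(\br+\bp)\bmu'$, $A'=4\pi rAe^{2\lambda}(E+S)$, and the algebraic identity
\[
e^{2\lambda}\Big(\frac m{r^2}+4\pi r\bp\Big)=\bmu'+(2r\bmu'+1)e^{2\lambda}\frac f{r^2}.
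\]
The result is
\begin{equation}\label{Qid}
\begin{split}
\cQ_\xi(U)=\int A\Big(&(S-\bp)\xi'+\frac{2(p-\bp)\xi}r-(E+S-\br-\bp)\bmu'\xi\\
&-(E+S)(2r\bmu'+1)e^{2\lambda}\frac{f\xi}{r^2}\Big)\dx .
\end{split}
\end{equation}
The integrand is supported in $B$, and $\xi'$ and $\xi/r$ are bounded. So the bracket is $O(|u|+\cK+\Omega)$. By Lemma \ref{lem:prod}, we commit an error $O(d^2)$ if we replace $A$ by $\bar A$, and $(E+S)e^{2\lambda}$ by $(\br+\bp)e^{2\bl}$ in the last term. By \eqref{relp}, the same is true if we replace $S-\bp$ and $p-\bp$ by $P'(\br)u$. Fubini's theorem, applied to the term containing $f$, gives (a).

(b) The function $z\mapsto P'(Q^{-1}(z_+))$ has derivative $P''/Q'$ for $z>0$, so it is locally Lipschitz by (P$_2$). All other coefficients in $\omega_\kappa$ are $C^1$ in $\kappa$.

(c) On $(0,R)$, \eqref{asym} gives $\omega_{\kappa_0}=a\phi_i'-\int_r^Rb\phi_i\dd s$. Hence $\omega_{\kappa_0}'=-\nu_iw\phi_i=-\nu_i\chi_i$ there. Since $P'(\br)\to0$ at the surface, $\omega_{\kappa_0}=\tilde\omega$ on $(0,R)$. For $r\ge R$ we have $\omega_{\kappa_0}=-\bmu'\xi_i$. On this range $\omega_{\kappa_0}-\tilde\omega$ is bounded and Lipschitz, and it vanishes at $R$.
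\end{proof}

\section{Instability in the growing mode regime}\label{sec:grow}

Bars and the distance $d$ now refer to $\kappa_0$. We write $x=(x_i)_{i\le i_0}$ and $y=(y_i)_{i\le i_0}$.

\begin{lemma}[Dynamics in $\cI$]\label{lem:ode}
There are $\eps_1,C>0$ with the following property. Suppose that an admissible weak solution starts from $U_0\in\cI$ and stays in $\cU_\eps$, where $\eps\le\eps_1$. Then, for a.e.\ $t$, we have $U(t)\in\cI$ and
\begin{gather}
|x|+|y|\le Cd\le C^2\eps,\qquad d^2+|\cF(U_0)|\le C|x|^2,\label{control}\\
|\dot x_i-y_i|+|\dot y_i+\nu_ix_i|\le C|x|^2\qquad(i\le i_0).\label{ode}
\end{gather}
\end{lemma}

\begin{proof}
Invariance follows from Definition \ref{def:weak}(c), which also gives $\cF(U(t))\le\cF(U_0)<0$. By \eqref{rough} and Lemma \ref{lem:prod}, we obtain the first part of \eqref{control} and
\[
|M-\bar M|\le|\cF(U_0)|\le|\cF(U(t))|\le Cd^2 .
\]
Thus \eqref{coer} yields $C^{-1}d^2+|\cF(U_0)|\le Cd^4+C|x|^2$. For small $\eps_1$, this is the second part of \eqref{control}.

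By \eqref{weak},
\[
\dot x_i-y_i=-\int\big(Ae^{-4\lambda}Z-1\big)e^{2\lambda}J\xi_i\dx .
\]
Since $\bar Ae^{-4\bl}Z=1$, this is $O(d^2)$ by Lemma \ref{lem:prod}. By \eqref{weak}, Lemma \ref{lem:vir} and an integration by parts,
\[
-\dot y_i=\cQ_{\xi_i}=\int_0^\infty\tilde\omega f'\dd r+O(d^2)=\nu_ix_i+\tilde\omega(\infty)(M-\bar M)+O(d^2).
\]
Together with \eqref{control}, these estimates prove \eqref{ode}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:grow}]
(a) By Lemma \ref{lem:spec}(b), $\nu_i<0$ for every $i\le i_0$. For small $\eps$, Lemma \ref{lem:ode} gives $|x\cdot y|\le1$ and
\[
\frac{\rm d}{{\rm d}t}(x\cdot y)\ge|y|^2+\sum_i|\nu_i|x_i^2-C\eps|x|^2\ge C^{-1}\big(|x\cdot y|+|\cF(U_0)|\big).
\]
Therefore $T\le C\int_{-1}^1(|s|+|\cF(U_0)|)^{-1}\dd s$, which is the stated bound.

(b) Since $C_c^\infty((0,R))$ is dense in $\cH$, we can choose $\psi$ with $H(\psi)<0$ and $\int_0^Rw\psi\phi_1\dd r=1$. Then $M(U_0)=\bar M$. Expanding \eqref{Fid} and using the equality in \eqref{Ilim}, we get $\cF(U_0)=\frac12\delta^2H(\psi)+o(\delta^2)<0$. So $U_0\in\cI$. Moreover $y(0)=0$, $x_1(0)=\delta$ and $|x(0)|\le C|\delta|$.

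Put $Y=(\sigma^2|x|^2+|y|^2)^{1/2}$ and $Y_1=\sigma x_1+y_1$. Since $|\nu_i|\le\sigma^2$, \eqref{ode} gives
\[
\dot Y\le\sigma Y+CY^2,\qquad |\dot Y_1-\sigma Y_1|\le CY^2,
\]
with $C$ independent of $\eps\le\eps_1$. Fix a small $\vartheta_0\in(0,1)$ and take $\delta_0<\vartheta_0$. Define $t_\delta$ by $|\delta|e^{\sigma t_\delta}=\vartheta_0$, and suppose that $T>t_\delta$.

As long as $t\le t_\delta$ and $Y\le2Y(0)e^{\sigma t}$, Gr\"onwall's inequality gives $Y\le Y(0)e^{\sigma t+C\vartheta_0}$. For small $\vartheta_0$, the bound $Y\le2Y(0)e^{\sigma t}$ therefore persists on $[0,t_\delta]$. Consequently
\[
|Y_1(t_\delta)|\ge\sigma\vartheta_0-C\vartheta_0^2\ge\tfrac12\sigma\vartheta_0 .
\]
If $\eps$ is small compared with $\vartheta_0$, this contradicts \eqref{control}. Hence $T\le t_\delta\le\sigma^{-1}\log(1/|\delta|)$.
\end{proof}

\section{Instability in the marginal regime}\label{sec:marg}

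Suppose that the star is marginal, so that $i_0=1$ and $\nu_1=0$. The force along $\phi_1$ is then quadratic, and it has the same size as the error in \eqref{ode}. To separate the two, we expand around the neighbouring star that has the same value of $x_1$ as $U$.

\begin{lemma}\label{lem:marg}
For every $K\ge1$ there are $\eps,C>0$ with the following property. Let $U\in\cU_\eps$ satisfy
\[
\delta:=\iota(M-\bar M)\ge0,\qquad \cF(U)\le K\zeta^{3/2},\qquad\text{where }\ \zeta:=\delta+x_1(U)^2 .
\]
Then $-\iota\,\cQ_{\xi_1}(U)\ge C^{-1}\zeta$ and $|y_1(U)|\le C\zeta^{3/4}$.
\end{lemma}

\begin{proof}
\step1 By Lemma \ref{lem:spec}(b), $\partial_\kappa m_\kappa$ at $\kappa_0$ is a non-zero multiple of $\phi_1$, extended by zero. So $\kappa\mapsto\int_0^\infty m_\kappa\chi_1\dd r$ has non-zero derivative at $\kappa_0$. Hence there is a $\kappa$ with
\[
\int_0^\infty(m-m_\kappa)\chi_1\dd r=0,\qquad |\kappa-\kappa_0|\asymp|x_1(U)|\le C\eps .
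\]
By \eqref{nondeg},
\begin{equation}\label{gap}
\iota(M-M_\kappa)\asymp\zeta\le C\eps,
\end{equation}
and $|M-M_{\kappa'}|\le C\zeta$ for all $\kappa'$ between $\kappa_0$ and $\kappa$.

\step2 Apply \eqref{Fid} with a star $\kappa'$ as background and a nearby star $\kappa''$ as the state. Then $\cE=\Psi(E)\le|u||1-\bar h/h(E)|$. On the set where $VE\ne0$ we have $z_{\kappa'}<0<z_{\kappa''}$, so both $V$ and $E$ are $O(|\kappa''-\kappa'|)$ there. Thus every term in \eqref{Fid} is $O(|\kappa''-\kappa'|^2)$. It follows that $N_\kappa$ is differentiable, with $\partial_\kappa M_\kappa=c_\kappa\partial_\kappa N_\kappa$. Therefore
\[
\partial_\kappa\big(c_\kappa^{-1}\cF_\kappa(U)\big)=(M-M_\kappa)\,\partial_\kappa(c_\kappa^{-1}).
\]
Integrating from $\kappa_0$, we obtain $\cF_\kappa(U)\le C\zeta^{3/2}$. Let $d$ be the distance from $U$ to the star $\kappa$. Lemma \ref{lem:coer} and \eqref{gap} give $d^2\le C\zeta^{3/2}$. By Lemma \ref{lem:prod}, $|y_1|\le Cd\le C\zeta^{3/4}$.

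\step3 Put $\omega_0=\bmu'(R)\xi_1(R)>0$. The weight $V=V_\kappa$ is Lipschitz in $\kappa$, uniformly in $r$. So Lemma \ref{lem:vir}(b) and (c) give $|\omega_\kappa+\omega_0|\le CV_\kappa+C|\kappa-\kappa_0|$. By Lemma \ref{lem:vir}(a),
\[
\cQ_{\xi_1}(U)=-\omega_0(M-M_\kappa)+O\big(d^2+|\kappa-\kappa_0|d\big)=-\omega_0(M-M_\kappa)+O(\zeta^{5/4}).
\]
For small $\eps$, the lower bound follows from \eqref{gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:marg}]
For a.e.\ $t$ we have $\cF(U(t))\le\delta^{3/2}\le\zeta^{3/2}$. Lemma \ref{lem:marg} with $K=1$ and \eqref{weak} give
\[
\iota\,\dot y_1=-\iota\,\cQ_{\xi_1}\ge C^{-1}\big(\delta+|y_1|^{4/3}\big).
\]
Hence $T\le C\int_\R(\delta+|s|^{4/3})^{-1}\dd s\le C\delta^{-1/4}$.
\end{proof}

\section{Existence of regular solutions leaving the star}\label{sec:exist}

In this section we assume (P$_3$) and use the coordinate $s$ of \eqref{label}. Barred quantities and $Z$ are evaluated at $s$, and the other quantities at $r=X(t,s)$. Dots and primes denote $\partial_t$ at fixed $s$ and $\partial_s$. We define $\theta$ by $e^{2\lambda}J/E=sZ\theta$, and put
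\[
\tau=R^2-s^2,\qquad \tilde E=\frac E{\br},\qquad\tilde\rho=\frac\rho{\br},\qquad \Phi(s,\tilde\rho)=\frac{P(\br\tilde\rho)}{\tau\br}.
\]
By \eqref{alg}, \eqref{metric} and \eqref{label}, a small pair $(\eta,\theta)$ determines the state through
\begin{equation}\label{recover}
\begin{gathered}
\tilde E=\frac1{(1+\eta)^2(1+\eta+s\eta')},\qquad e^{-2\lambda}=1-\frac{2\bar m}{s(1+\eta)},\\
(\tilde E-\tilde\rho)\big(\tilde E+\tau\Phi(s,\tilde\rho)\big)=\tilde E^2e^{-4\lambda}Z^2s^2\theta^2,\qquad v=\frac J{E+p},\\
\frac SE=1-\frac{\tilde\rho-\tau\Phi}{\tilde E},\qquad
\log A=-4\pi\int_s^R\frac{e^{2\lambda}(1+S/E)}{1+\eta}\,\br\,s\dd s .
\end{gathered}
\end{equation}
The first equation of \eqref{evol} says that $\dot X=e^{\mu-\lambda}J/E$, and it implies $\partial_t(r^2E)+\partial_r(r^2E\dot X)=0$. As $S-J^2/E=\rho p/E$, the second equation then becomes
\[
r^2E\,sZ\dot\theta=-\partial_r\Big(r^2A\frac{\rho p}E\Big)+A\big(2rp-e^{2\lambda}m(E+S)\big).
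\]
We also have $p-\rho p/E=pJ^2/(E(E+p))$. So \eqref{evol} is equivalent, inside the fluid, to $\dot\eta=\mathfrak F_1$ and $\dot\theta=\mathfrak F_2$, where
\begin{equation}\label{sys}
\begin{aligned}
\mathfrak F_1(\eta,\theta)&=Ae^{-4\lambda}Z\theta,\\
\mathfrak F_2(\eta,\theta)&=-\frac{(1+\eta)^2}{sZ\br}\Big(\frac{A\rho p}E\Big)'+\frac{2Ae^{-4\lambda}Z\theta^2p}{(1+\eta)(E+p)}-\frac{Ae^{2\lambda}\bar m\,(1+S/E)}{Zs^3(1+\eta)^2}.
\end{aligned}
\end{equation}
The map $\mathfrak F_1$ is odd in $\theta$, and $\mathfrak F_2$ is even in $\theta$. For states at rest,
\begin{equation}\label{rest}
sZ\,\mathfrak F_2(\eta,0)=-\frac{A(\rho+p)}\rho\,\partial_r\big(Q(\rho)+\mu\big).
\end{equation}
The last factor is a function of $s,\eta,\eta',\eta''$ that vanishes for $\eta=0$. Its linearisation is given by \eqref{lin} with $g=-4\pi s^3\br\eta$. Hence the system takes the form
\begin{equation}\label{sys2}
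\dot\eta-\theta=\cN_1(\eta,\theta),\qquad \dot\theta+L\eta=\cN_2(\eta,\theta),
\end{equation}
where $\cN_1$ and $\cN_2$ vanish to second order at the origin, and $L$ is the operator \eqref{L}. It satisfies $L\eta_i=\nu_i\eta_i$, and it is symmetric for
\[
\langle F,\eta\rangle=\int_0^Rw\,(s^3\br)^2F\eta\dd s .
\]

We now choose the function spaces. Let $\partial=(\tau/s)\partial_s$, and let $\cY_0$ be the space of bounded continuous functions on $(0,R)$. With the natural norms, put
\begin{gather*}
\cY_1=\{F\mid F,\tau F'\in\cY_0\},\qquad \cY_*=\{F\mid F,\partial F\in\cY_0\},\\
\cY_2=\{F\mid F,\,F'/s,\,\tau F''\in\cY_0\}.
\end{gather*}
If the star has a growing mode, let $\mathfrak m$ be the counting measure on $\{0,\sigma,2\sigma,\dots\}$. If it is marginal, let $\mathfrak m$ be Lebesgue measure on $(0,\infty)$ plus the unit mass at $0$. For $T\ge1$, we consider functions
\[
F(t)=\int e^{kt}\hat F(k)\dd\mathfrak m(k)\quad(t\le-T),\qquad
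\|F\|_{0,T}=\int e^{-kT}\|\hat F(k)\|_\infty\dd\mathfrak m(k).
\]
We also use the norms
\begin{align*}
\|F\|_{1,T}&=\|F\|_{0,T}+\|\dot F\|_{0,T}+\|\tau F'\|_{0,T},\\
\|F\|_{*,T}&=\|F\|_{0,T}+\|\tau\dot F\|_{0,T}+\|\partial F\|_{0,T},\\
\|F\|_{2,T}&=\|F\|_{0,T}+\|\dot F\|_{1,T}+\|F'/s\|_{0,T}+\|\tau F''\|_{0,T}.
\end{align*}
For $i\in\{0,1,*,2\}$, let $\cA_i$ be the Banach space of those $F$ for which $\hat F$ is strongly measurable with values in $\cY_i$ and $\|F\|_{i,T}<\infty$. It contains $\cY_i$ as the subspace of time-independent functions. Products correspond to convolutions in $k$. By the Leibniz rule, $\cA_0$, $\cA_1$ and $\cA_*$ are therefore Banach algebras.

\begin{lemma}\label{lem:anal}
The map $(\cN_1,\cN_2)$ is analytic from a ball about the origin in $\cA_2\times\cA_1$ to $\cA_1\times\cA_0$. The radius of the ball and the bounds on the power series are independent of $T$.
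\end{lemma}

\begin{proof}
By \eqref{asym}, $\tau\asymp\br^{\gamma-1}$ and $|\partial\br|\le C\br$. Also $\partial\tau=-2\tau$. By (P$_3$) and Cauchy's estimate, $\Phi$ and $\partial\Phi$ are bounded and holomorphic in $\tilde\rho$ on a fixed disc about $1$. Thus $\Phi$ is a convergent power series in $\tilde\rho-1$ with coefficients in $\cY_*$. The functions $\tau$, $Z^{\pm1}$ and $\bar m/s$ also lie in $\cY_*\subset\cY_1$.

If $\eta\in\cA_2$ and $\theta\in\cA_1$, the definitions of the norms give
\[
\eta\in\cA_1\cap\cA_*,\qquad s\eta'\in\cA_*,\qquad s^2\theta^2\in\cA_* .
\]
Hence $\tilde E\in\cA_*$ and $e^{\pm2\lambda}\in\cA_1\cap\cA_*$ depend analytically on $\eta$. At the star, the $\tilde\rho$-derivative of the equation for $\tilde\rho$ in \eqref{recover} is $-(1+\bp/\br)$, which is invertible in $\cY_*$. By the analytic implicit function theorem, $\tilde\rho\in\cA_*$ depends analytically on $(\eta,\theta)$. The same follows for $S/E$ and $p/(E+p)$.

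The integrand of $\log A$ is $s\br$ times an element of $\cA_*$. Since $\br\le C\tau$, we obtain $A\in\cA_1\cap\cA_*$, and so $\mathfrak F_1\in\cA_1$. Finally, $A\rho p/E=\tau\br\,\Xi$ with $\Xi=A\tilde\rho\Phi/\tilde E\in\cA_*$, and
\[
\frac{(\tau\br\,\Xi)'}{s\br}=\partial\Xi+\Big(\frac{\partial\br}{\br}-2\Big)\Xi\in\cA_0 .
\]
The other two terms of $\mathfrak F_2$ are products of elements of $\cA_0$. Only algebra inequalities and norms of time-independent functions have been used, so all bounds are uniform in $T$.
\end{proof}

The linear system $\dot\eta-\theta=F_1$, $\dot\theta+L\eta=F_2$ is solved by
\[
\hat\eta=(k^2+L)^{-1}(k\hat F_1+\hat F_2),\qquad\hat\theta=k\hat\eta-\hat F_1 .
\]
We write $(\eta,\theta)=\mathcal S(F_1,F_2)$. By Lemma \ref{lem:spec}(c), $\mathcal S$ is bounded from $\cA_1\times\cA_0$ to $\cA_2\times\cA_1$, uniformly in $T$, on the following subspaces:
\begin{enumerate}
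\item[(i)] data supported in $k\ge2\sigma$, if the star has a growing mode;
\item[(ii)] data orthogonal to $\eta_1$, if the star is marginal.
\end{enumerate}
In each case the solution has the same property as the data.

In the marginal case, let $\mathcal B(\eta,\eta)$ be the quadratic part of $\cN_2(\eta,0)$, with $\mathcal B$ symmetric and bilinear. Put
\[
q=\mathcal B(\eta_1,\eta_1)\in\cY_0,\qquad\Gamma=\langle q,\eta_1\rangle .
\]
By Lemma \ref{lem:spec}(c), there is $\eta_*\in\cY_2$ with $L\eta_*=q-\Gamma\eta_1$.

\begin{lemma}\label{lem:sign}
If the star is marginal, then $\iota\Gamma<0$.
\end{lemma}

\begin{proof}
For small $x\in\R$, let $U_x$ be the state at rest with displacement $\eta=x\eta_1+x^2\eta_*$. Its mass is $\bar M$, and $m-\bar m=-4\pi x\phi_1+O(x^2)$. So $x_1(U_x)=-4\pi x+O(x^2)$. The choice of $\eta_*$ gives
\[
\mathfrak F_2(\eta,0)=\Gamma x^2\eta_1+O(|x|^3)\quad\text{in }\cY_0 .
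\]
Integrating by parts in \eqref{virial} and using \eqref{rest}, we obtain
\begin{align*}
\cQ_{\xi_1}(U_x)&=-\int A(\rho+p)\,\partial_r(Q(\rho)+\mu)\,\xi_1\dx\\
&=4\pi\int_0^Rs^3\br\,Z\,\mathfrak F_2(\eta,0)\,\xi_1(X)\dd s=4\pi\Gamma x^2+O(|x|^3).
\end{align*}
The density of $U_x$ is Lipschitz in $(x,r)$, and $\partial_xm$ vanishes at the centre and at the surface. Another integration by parts, over the fluid region, gives
\begin{align*}
\frac{\rm d}{{\rm d}x}N(U_x)&=\int\Big(\frac{e^\lambda}h\,\partial_r\partial_xm+4\pi rne^{3\lambda}\partial_xm\Big)\dd r\\
&=\int\frac{e^\lambda}h\,\partial_r(Q(\rho)+\mu)\,\partial_xm\dd r=O(x^2).
\end{align*}
Hence $\cF(U_x)=O(|x|^3)$. Lemma \ref{lem:marg} applies with $\delta=0$ and gives $-\iota\,\cQ_{\xi_1}(U_x)\ge C^{-1}x^2$ for small $x$. Letting $x\to0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\step1 We solve \eqref{sys2} with real-valued functions.

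\case1{growing mode} The pair $\mathbf u_0=\pm e^{\sigma t}(\eta_1,\sigma\eta_1)$ solves the linearised system, and its norm in $\cA_2\times\cA_1$ is $O(e^{-\sigma T})$. If $\mathbf u$ is supported in $k\ge2\sigma$, then $\cN(\mathbf u_0+\mathbf u)=O(e^{2\sigma t})$ as $t\to-\infty$. So this function is also supported in $k\ge2\sigma$. By Lemma \ref{lem:anal}, the map
\[
\mathbf u\longmapsto\mathcal S\cN(\mathbf u_0+\mathbf u)
\]
is a contraction of the ball of radius $e^{-\sigma T}$ when $T=T_0$ is large. Its fixed point gives a solution $\mathbf u_0+\mathbf u$ with $\mathbf u=O(e^{2\sigma t})$ in $\cY_2\times\cY_1$.

\case2{marginal star} Put $[F]_{i,j}=\sup_{T\ge T_0}T^j\|F\|_{i,T}$. The function $|t|^{-j}$ has transform $k^{j-1}/(j-1)!$, so $\||t|^{-j}\|_{0,T}=T^{-j}$. If $F$ is independent of $s$ and $\mathcal JF=\int_{-\infty}^tF$, then $\|\mathcal JF\|_{0,T}=\int_T^\infty\|F\|_{0,T'}\dd T'$. Therefore
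\begin{equation}\label{integ}
[\mathcal JF]_{i+1,j}\le\Big(\frac1j+\frac1{T_0}\Big)[F]_{i,j+1},\qquad i=0,1 .
\end{equation}
By Lemma \ref{lem:sign} we may define $x_0=6/(\Gamma t^2)$, which solves $\ddot x_0=\Gamma x_0^2$. We seek
\[
\eta=(x_0+x)\eta_1+x_0^2\eta_*+\eta^\perp,\qquad \theta=(\dot x_0+y)\eta_1+\theta^\perp,
\]
where $x,y$ are scalar functions of $t$ and $\eta^\perp,\theta^\perp$ are orthogonal to $\eta_1$. The unknown $\mathbf u=(x,y,\eta^\perp,\theta^\perp)$ is measured by
\[
\|\mathbf u\|=\max\big\{3[x]_{2,4},\ [y]_{1,5},\ [\eta^\perp]_{2,5},\ [\theta^\perp]_{1,5}\big\}.
\]
Define
\[
F_1=\cN_1(\eta,\theta)-2x_0\dot x_0\eta_*,\qquad F_2=\cN_2(\eta,\theta)-(x_0^2+2x_0x)q ,
\]
and let $\perp$ denote the projection orthogonal to $\eta_1$. Since $2\Gamma x_0=12t^{-2}$, the system \eqref{sys2} holds if
\begin{equation}\label{fix}
\begin{gathered}
x=\mathcal J\big(y+\langle F_1,\eta_1\rangle\big),\qquad y=\mathcal J\big(12t^{-2}x+\langle F_2,\eta_1\rangle\big),\\
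(\eta^\perp,\theta^\perp)=\mathcal S\big(F_1^\perp,\ F_2^\perp+2x_0x\,q^\perp\big).
\end{gathered}
\end{equation}

Let $\|\mathbf u\|\le K$, with $T_0$ large depending on $K$. Then $\|\eta\|_{2,T}\le CT^{-2}$ and $\|\theta\|_{1,T}\le CT^{-3}$ for $T\ge T_0$. By Lemma \ref{lem:anal} and the parity in $\theta$, the partial derivatives satisfy, in operator norm,
\begin{align*}
D_\eta\cN_1&=O(T^{-3}),& D_\theta\cN_1&=O(T^{-2}),\\
D_\eta\cN_2&=2\mathcal B(x_0\eta_1,\cdot)+O_K(T^{-4}),& D_\theta\cN_2&=O(T^{-3}).
\end{align*}
The map $\mathcal B$ acts at each time separately, so $\mathcal B(x_0\eta_1,x\eta_1)=x_0xq$. It follows that $\mathbf u\mapsto(F_1,F_2)$ has Lipschitz constant $O_K(T_0^{-1})$ for the norm $[F_1]_{1,5}+[F_2]_{0,6}$. At $\mathbf u=0$, parity gives $\|F_1\|_{1,T}\le CT^{-5}$ and $\|F_2\|_{0,T}\le CT^{-6}$.

By \eqref{integ}, the linear map $(x,y)\mapsto(\mathcal Jy,\mathcal J(12t^{-2}x))$ has norm at most $\frac45+O(T_0^{-1})$. Also $[x_0xq^\perp]_{0,5}\le CT_0^{-1}\|\mathbf u\|$. Thus the right-hand side of \eqref{fix} has Lipschitz constant $\frac45+O_K(T_0^{-1})$, and its value at $0$ has norm at most some $C_1$ independent of $K$ and $T_0$. For $K=10C_1$ and large $T_0$, it is a contraction of the ball of radius $K$. The fixed point gives
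\[
\eta=\frac6{\Gamma t^2}\,\eta_1+O(t^{-4})\ \text{ in }\cY_2,\qquad\theta=O(|t|^{-3})\ \text{ in }\cY_1 .
\]
By Lemma \ref{lem:sign}, this is the expansion in (b) with $C_0=6/|\Gamma|$.

\step2 In both cases, after increasing $T_0$, the map $s\mapsto X(t,s)$ is a $C^1$ diffeomorphism of $[0,R]$ onto $[0,R(t)]$. Define $(\rho,v)$ by \eqref{recover} for $r<R(t)$, and by zero otherwise. Since $\tilde\rho,\tilde E\in\cA_*$ and $\theta\in\cA_1$, the pair $(\rho,v)$ is $C^1$ for $0<r<R(t)$ and Lipschitz near the centre. As $t\to-\infty$, we have $\tilde\rho\to1$ and $v\to0$ uniformly. The physical vacuum condition follows from \eqref{asym}.

The equations \eqref{evol} hold classically inside and outside the fluid. The functions $E,J,S,p$ are continuous and vanish at the surface, so \eqref{evol} also holds in distributions. The mass is $\bar M$ by \eqref{label}. The baryon flux vanishes at the centre and at the surface, so $N$ is constant and equals its limit $\bar N$. Thus the solution is regular.

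Finally, $\eta_1(R)>0$ gives $R(t_1)\ne R$ for some $t_1\le-T_0$. Then $E(t_1)\ne\br$, since their supports differ. Restricting the solution to $[t_0,t_1]$ and letting $t_0\to-\infty$ proves the last assertion.
\end{proof}

\appendix

\section{The pulsation operator}

Discreteness of the spectrum is known \cite{Mak16,HL}. We include a proof because we also need pointwise estimates. Put $\varpi=r^3\br$. Then $-(a(\varpi\eta)')'-b\varpi\eta=w\varpi L\eta$, where
\begin{equation}\label{L}
L\eta=-\frac{(a\varpi^2\eta')'}{w\varpi^2}+\ell\eta,\qquad \ell=-\frac{(a\varpi')'+b\varpi}{w\varpi}.
\end{equation}
By (P$_2$), $|\rho Q''|\le CQ'$ for bounded $\rho$. With \eqref{asym}, this shows that $4\pi a\varpi'=\bar A(3\br Q'(\br)-r\bmu')$ has derivative $O(r)$. Since $b\varpi=O(r)$ and $w\varpi\asymp r$, we get $\ell\in\cY_0$. In the same way,
\begin{equation}\label{weights}
w\varpi^2\asymp r^4(R-r)^\alpha,\quad a\varpi^2\asymp r^4(R-r)^{\alpha+1},\quad |(\log a\varpi^2)'|\le\frac C{r(R-r)} .
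\end{equation}
So $L:\cY_2\to\cY_0$ is bounded. Also $\varpi\cY_2\subset\cH$.

\begin{lemma}\label{lem:spec}
Suppose {\rm(P$_1$)--(P$_2$)} hold.
\begin{enumerate}
\item[(a)] $C_c^\infty((0,R))$ is dense in $\cH$. The form $H$ has discrete and simple spectrum in $L^2(w\dd r)$. Its eigenfunctions are $\phi_i=\varpi\eta_i$, with $\eta_i\in\cY_2$ and $\eta_i(R)\ne0$.
\item[(b)] Zero is an eigenvalue if and only if $\partial_\kappa M_\kappa=0$ at $\kappa_0$. In that case $\partial_\kappa m_\kappa$ is a corresponding eigenfunction.
\item[(c)] Let $F\in\cY_0$. If $\nu_1<0$ and $k\ge2\sigma$, then $(k^2+L)\eta=F$ has a unique solution $\eta\in\cY_2$. If $\nu_1=0$, $k\ge0$ and $\langle F,\eta_1\rangle=0$, it has a unique solution $\eta\in\cY_2$ with $\langle\eta,\eta_1\rangle=0$. In both cases, with $C$ independent of $k$,
\[
k^2\|\eta\|_\infty+k\|\tau\eta'\|_\infty+\|\eta\|_{\cY_2}\le C\|F\|_\infty .
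\]
\end{enumerate}
\end{lemma}

\begin{proof}
\step1 For $g\in\cH$, the Cauchy--Schwarz and Hardy inequalities at the two endpoints give
\begin{equation}\label{hardy}
\sup_{(0,R)}\frac{g^2}{r^3(R-r)^\alpha}+\int_0^R\frac{g^2\dd r}{r^4(R-r)^{1+\alpha}}\le C\int_0^Rag'^2\dd r .
\end{equation}
Density follows by cutting off and mollifying. Since $b\le Cw$ and $w\asymp r^{-2}(R-r)^{-\alpha}$, the form $H$ is bounded below and $\cH$ embeds compactly in $L^2(w\dd r)$. Hence the spectrum is discrete.

\step2 Let $\nu\in\R$ and $F\in\cY_0$, and let $\varpi\eta\in\cH$ solve $L\eta=\nu\eta+F$ weakly. We claim that $\eta\in\cY_2$. In the interior, $\eta$ is $C^2$ and
\[
(a\varpi^2\eta')'=w\varpi^2F_*,\qquad F_*=(\ell-\nu)\eta-F .
\]
The right-hand side is integrable, so $a\varpi^2\eta'$ has limits at $0$ and $R$. By \eqref{hardy}, $\int_0^Ra\varpi^2\eta'^2\dd r<\infty$. Since $1/(a\varpi^2)$ is not integrable at either endpoint, both limits vanish. Thus
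\begin{equation}\label{flux}
\eta'(r)=\frac1{a\varpi^2}\int_0^rw\varpi^2F_*\dd s=-\frac1{a\varpi^2}\int_r^Rw\varpi^2F_*\dd s .
\end{equation}
By \eqref{hardy}, $|\eta|\le Cr^{-3/2}(R-r)^{-\alpha/2}$. The first formula in \eqref{flux} gives $\eta'=O(r^{-1/2})$, so $\eta$ is bounded near $0$. If $\eta=O((R-r)^{-j})$ with $0\le j\le\alpha/2$, the second formula gives $\eta'=O((R-r)^{-j})$. After finitely many iterations, $\eta$ is bounded near $R$. Now \eqref{flux} gives $|\eta'|\le Cr$, and the equation and \eqref{weights} bound $\tau\eta''$. This proves the claim, together with
\begin{equation}\label{graph}
\|\eta\|_{\cY_2}\le C\big(\|\eta\|_\infty+\|L\eta\|_\infty\big).
\end{equation}
If $F=0$, then $|\eta'(r)|\le C\sup_{[r,R]}|\eta|$ near $R$. So $\eta(R)=0$ forces $\eta=0$ near $R$, and hence everywhere. This gives $\eta_i(R)\ne0$ and simplicity, and proves (a).

\step3 Let $g=\partial_\kappa m_\kappa$ at $\kappa_0$. Differentiating \eqref{TOV} and using \eqref{lin} gives $(ag')'+bg=0$ on $(0,R)$. The function $ag'=\bar A\,\partial_\kappa z_\kappa$ is bounded, and it is non-zero at $r=0$. So $g\ne0$ and $\int_0^Rag'^2\dd r<\infty$. Also $g(0)=0$ and $g(R)=\partial_\kappa M_\kappa$. If $\partial_\kappa M_\kappa=0$, then $g$ is an eigenfunction with eigenvalue zero.

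Conversely, let $\phi$ be such an eigenfunction. By Step 2, $a\phi'$ is bounded. The Wronskian $a(g'\phi-g\phi')$ is constant and tends to zero at $r=0$. So $g$ is a multiple of $\phi$, and $g(R)=0$. This proves (b).

\step4 For the stated values of $k$, the spectral theorem and Step 2 show that $k^2+L$ is a bounded bijection between the stated spaces. Its inverse depends continuously on $k$, so the estimate in (c) holds for $k$ in bounded sets.

For large $k$, put $K=k^{-2}\|F-\ell\eta\|_\infty$. Multiplying the equation by $w\varpi^2(\pm\eta-K)_+$ and integrating gives $|\eta|\le K$. Hence $k^2\|\eta\|_\infty\le2\|F\|_\infty$ once $k^2\ge2\|\ell\|_\infty$, and \eqref{graph} bounds $\|\eta\|_{\cY_2}$. Finally, Taylor's formula on $[r,r+\frac{R-r}{2k}]$ gives
\[
\|\tau\eta'\|_\infty\le C\big(k\|\eta\|_\infty+k^{-1}\|\tau\eta''\|_\infty\big)\qquad(k\ge1),
\]
which completes the proof of (c).
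\end{proof}

\begin{thebibliography}{99}

\bibitem{CCCY} J.~A. Carrillo, S.~R. Charles, G.-Q.~G. Chen and D.~Yuan, Nonlinear stability and instability of finite-energy solutions of the compressible Euler--Riesz equations with general pressure laws, arXiv:2607.26782.

\bibitem{Chandra} S.~Chandrasekhar, The dynamical instability of gaseous masses approaching the Schwarzschild limit in general relativity, \emph{Astrophys. J.} 140 (1964).

\bibitem{Charles} S.~R. Charles, Nonlinear stability and instability of rotating Riesz star solutions of the compressible Euler--Riesz equations, arXiv:2607.27925.

\bibitem{CCL} M.~Cheng, X.~Cheng and Z.~Lin, Expanding solutions near unstable Lane--Emden stars, \emph{Comm. Math. Phys.} (2025).

\bibitem{Chet} N.~G. Chetaev, \emph{The Stability of Motion}, Pergamon Press, 1961.

\bibitem{CP} A.~Comech and D.~Pelinovsky, Purely nonlinear instability of standing waves with minimal energy, \emph{Comm. Pure Appl. Math.} 56 (2003).

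\bibitem{Costin} O.~Costin, \emph{Asymptotics and Borel Summability}, Chapman \& Hall/CRC, 2009.

\bibitem{Daf} C.~M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Ration. Mech. Anal.} 70 (1979).

\bibitem{DIT} M.~M. Disconzi, M.~Ifrim and D.~Tataru, The relativistic Euler equations with a physical vacuum boundary: Hadamard local well-posedness, rough solutions, and continuation criterion, \emph{Arch. Ration. Mech. Anal.} 245 (2022).

\bibitem{GS} Y.~Guo and W.~A. Strauss, Instability of periodic BGK equilibria, \emph{Comm. Pure Appl. Math.} 48 (1995).

\bibitem{HL} M.~Had\v zi\'c and Z.~Lin, Turning point principle for relativistic stars, \emph{Comm. Math. Phys.} 387 (2021); arXiv:2006.09749.

\bibitem{HLR} M.~Had\v zi\'c, Z.~Lin and G.~Rein, Stability and instability of self-gravitating relativistic matter distributions, \emph{Arch. Ration. Mech. Anal.} 241 (2021); arXiv:1810.00809.

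\bibitem{HM} Z.~Hao and S.~Miao, On stability analysis for steady states of the free boundary hard phase model in general relativity, arXiv:2311.00955.

\bibitem{HX} Z.~Hao and J.~Xu, Linear stability and a turning point principle for barotropic liquid stars with a free boundary in general relativity, arXiv:2610.32138.

\bibitem{HTWW} B.~K. Harrison, K.~S. Thorne, M.~Wakano and J.~A. Wheeler, \emph{Gravitation Theory and Gravitational Collapse}, University of Chicago Press, 1965.

\bibitem{Jang} J.~Jang, Nonlinear instability theory of Lane--Emden stars, \emph{Comm. Pure Appl. Math.} 67 (2014).

\bibitem{KF} V.~V. Kozlov and S.~D. Furta, \emph{Asymptotic Solutions of Strongly Nonlinear Systems of Differential Equations}, Springer, 2013.

\bibitem{LWZ} Z.~Lin, Y.~Wang and H.~Zhu, Nonlinear stability of non-rotating gaseous stars, arXiv:2305.07088.

\bibitem{LW} Z.~Lin and X.~Wu, On the nonlinear instability of nonrotating stars, arXiv:2608.08335.

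\bibitem{Mak98} T.~Makino, On spherically symmetric stellar models in general relativity, \emph{J. Math. Kyoto Univ.} 38 (1998).

\bibitem{Mak16} T.~Makino, On spherically symmetric solutions of the Einstein--Euler equations, \emph{Kyoto J. Math.} 56 (2016); arXiv:1410.1234.

\bibitem{OV} J.~R. Oppenheimer and G.~M. Volkoff, On massive neutron cores, \emph{Phys. Rev.} 55 (1939).

\bibitem{RRK} D.~Radice, L.~Rezzolla and T.~Kellermann, Critical phenomena in neutron stars I: linearly unstable nonrotating models, arXiv:1007.2809.

\bibitem{RR} T.~Ramming and G.~Rein, Spherically symmetric equilibria for self-gravitating kinetic or fluid models in the nonrelativistic and relativistic case---a simple proof for finite extension, \emph{SIAM J. Math. Anal.} 45 (2013).

\end{thebibliography}

\end{document}
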